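\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\textup{N}}
\newcommand{\NE}{\textup{NE}}
\newcommand{\Nef}{\textup{Nef}}
\newcommand{\Psef}{\textup{Psef}}
\newcommand{\Supp}{\textup{Supp}}
\newcommand{\mult}{\textup{mult}}
\newcommand{\codim}{\textup{codim}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sP}{\mathscr{P}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A polynomial bound for the Picard number of Fano manifolds}
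\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Picard number of a smooth complex Fano variety is bounded by a polynomial in its dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, and let $\N^1(X)$ be the real vector space of numerical classes of divisors on $X$. Its dimension $\rho(X)$ is the \emph{Picard number} of $X$. Suppose that $X$ is a \emph{Fano manifold}, that is, $-K_X$ is ample. Then $\rho(X)$ is also the second Betti number of $X$. Fano manifolds of dimension $n$ fall into finitely many families by \cite{KMM}, and one would like to know how large $\rho(X)$ can be. The expected answer is $\rho(X)\le 9n/2$, a value reached by products of Del Pezzo surfaces of degree $1$ (see \cite[Remark 9]{Cas22}).

This is known for $n\le 4$, by the work of Mori and Mukai \cite{MM} and Casagrande \cite{Cas24}. In higher dimensions, linear bounds have been obtained under additional assumptions. If the nef cone $\Nef(X)$ equals the pseudo-effective cone $\Psef(X)$, then $\rho(X)\le n$ by \cite{Wis}; Druel extended this inequality to mildly singular varieties and described the case of equality in \cite{Dru}. The bound $\rho(X)\le 2n$ holds for toric varieties (\cite{Cas06}, see also \cite{HN}), for horospherical varieties (\cite{Pas}) and for spherical varieties (\cite{GH}). The generalized Mukai conjecture, proved in \cite{OAI}, gives $\rho(X)\le n$ when $X$ contains no rational curve of anticanonical degree $1$. For an arbitrary Fano manifold, the only estimate that we know of in the literature comes from the effective form of the boundedness theorem in \cite{KMM}, and it is doubly exponential in $n$.

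The purpose of this paper is to prove a polynomial bound, valid for all Fano manifolds.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that every complex Fano manifold $X$ of dimension $n$ satisfies
$$\rho(X)\le c\,n^{203}.$$
\end{thm}

\begin{rem}
We do not reach the expected linear bound, and we have not tried to optimize the exponent. By Example \ref{exmp:weak}, there is no polynomial bound for manifolds whose anticanonical divisor is only nef and big.
\end{rem}

The proof compares the cones $\sE_x\subset\N^1(X)$, for $x\in X$, where $\sE_x$ is spanned by the effective divisors which do not pass through $x$. It rests on two properties of Fano manifolds.

\begin{prop}\label{prop:isolated}
Let $D$ be an effective $\Q$-divisor on a Fano manifold $X$. If $x$ is an isolated point of the non-klt locus of $(X,D)$, then the class of $D$ lies in $\sE_x$.
\end{prop}

This is the general counterpart of the integrality property of Fano polytopes on which the toric bounds of \cite{VK}, \cite{Deb} and \cite{Cas06} are based.

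\begin{prop}\label{prop:special}
Let $X$ be a Fano manifold of dimension $n$. There is a point $y\in X$ such that $\big(X,\frac{1}{n+1}\Delta\big)$ is log canonical for every effective $\Q$-divisor $\Delta\equiv-K_X$ which does not pass through $y$.
\end{prop}

Here is an outline of the rest of the argument. We first show that the number of classes of rational curves of degree at most $2n$ is bounded by the exponential of a polynomial in $n$ (Proposition \ref{prop:count}). If $\rho(X)$ is very large, convex geometry then provides many divisor classes $v_1,\ldots,v_k$ such that each of these curves has a significant intersection with only a few of them (Proposition \ref{prop:sparse}).

For a finite set $T\ni y$, we consider a variant of the following linear program: maximize $\sum t_i$, where $0\le t_i\le 1$, subject to $-K_X-\sum t_iv_i\in\sE_x$ for all $x\in T$. The key step, Proposition \ref{prop:one_point}, is that adding a point to $T$ lowers the optimum by an amount which is polynomial in $n$ and independent of $k$. Otherwise, cutting down log canonical centers with nearly optimal divisors would contradict Proposition \ref{prop:isolated}. On the other hand, we find a rational curve on which all suitable nearly optimal divisors must have a point of definite multiplicity. Since we can prescribe points to be avoided, an average of such divisors has no point of this kind. This bounds $k$, and hence $\rho(X)$.

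\section{Notation and conventions}

We work over $\mathbb{C}$. Subvarieties are closed and irreducible. From now on, $X$ is a Fano manifold of dimension $n\ge2$, and we set
$$A=-K_X,\qquad m=\tfrac12\,n(n+1)^2,\qquad \theta=\frac{1}{48\,n^3m}.$$
The \emph{degree} of a curve $C$ is $A\cdot C$. Numerical and linear equivalence agree on $X$, and we use the same letter for a divisor and its class. The constants implied by the symbol $O(\cdot)$ are absolute.

The divisor $H=\frac12n(n+1)A$ is base point free by \cite{AS}, and $nH$ is $0$-regular with respect to $H$ by Kodaira vanishing. Hence $mA$ is very ample (see \cite[Example 1.8.22]{Laz}).

Let $\sC\subset\N_1(X)$ be the finite set of classes of rational curves of degree at most $2n$. It spans the Mori cone $\NE(X)$. We set
$$\Lambda=\lceil\log(8\,\#\sC)\rceil.$$

\begin{say}[The cones $\sE_Z$]\label{say:cones}
Given a subvariety $Z\subset X$, let $\sE_Z\subset \N^1(X)$ be the cone spanned by the effective divisors whose support does not contain $Z$. The Cox ring of $X$ is finitely generated by \cite[Corollary 1.3.2]{BCHM}, and $\sE_Z$ is spanned by the degrees of those generators which do not vanish identically on $Z$. Thus these cones are rational polyhedral and finite in number, and
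$$\Nef(X)\subset\sE_z\subset\sE_Z\subset\sE_X=\Psef(X)\quad\text{for } z\in Z,$$
with $\sE_z=\sE_Z$ when $z$ is general in $Z$. The dual cone $\sE_Z^\vee$ is contained in $\NE(X)$.

For a non-empty finite set $T\subset X$, we put $\sE_T=\bigcap_{x\in T}\sE_x$. A rational class in $\sE_T$ is represented by an effective $\Q$-divisor disjoint from $T$.
\end{say}

\begin{say}[Log canonical centers]\label{say:lc}
Let $D$ be an effective $\Q$-divisor on $X$. An \emph{lc center} of $(X,D)$ is the center of a divisor of discrepancy $-1$, provided that the pair is log canonical (lc) at its generic point. A \emph{stratum} is either an lc center or $X$ itself. We use the following facts from \cite[Theorems 9.1, 11.1 and 18.2]{Fuj}.
\begin{enumerate}
\item On the open set where $(X,D)$ is lc, an intersection of strata is a union of strata.
\item If $(X,D)$ is lc and $-(K_X+D)$ is ample, then the ideal sheaf of a union of lc centers has no higher cohomology. Hence any two strata meet, and by (1) there is a stratum contained in all the others.
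\item If $(X,D)$ is lc, then every $(K_X+D)$-negative extremal ray contains a curve $C$ with $-(K_X+D)\cdot C\le 2n$. Hence $K_X+D+2nA$ is nef.
\end{enumerate}
\end{say}

\section{Rational curves of small degree}

In this section we bound $\Lambda$ by a polynomial in $n$. The dimension count in the next lemma uses only that rational curves through a very general point are free; it was inspired by the proof of the generalized Mukai conjecture in \cite{OAI}.

\begin{lemma}\label{lemma:chain}
Any two distinct points $x,x'\in X$ lie on a connected union of rational curves of total degree at most $2n$.
\end{lemma}

\begin{proof}
Pick a very general point $z\in X$, so that every non-constant morphism $\p^1\to X$ through $z$ is free (\cite[II.3.11]{Kol}). Since $X$ is rationally connected, there is a morphism $f\colon\p^1\to X$ with
\begin{equation}\label{eq:three}
f(0)=x,\qquad f(1)=x',\qquad f(\infty)=z
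\end{equation}
(see \cite[IV.3.9]{Kol}). Set $d=\deg f^*A$, and let $d_0$ be the least degree of a connected union of rational curves through $x$ and $x'$.

Embed $X$ in $\p^N$ by $|mA|$, with $z=(1:0:\cdots:0)$. Let $V$ be the affine space of tuples of polynomials $P=(P_0,\ldots,P_N)$ in one variable $u$, with $P_0$ monic of degree $md$ and $\deg P_i<md$ for $i\ge 1$. The morphisms $\p^1\to X$ of degree $d$ satisfying \eqref{eq:three} form a locally closed subset of $V$. Let $Y$ be the closure of one of its components. Then $\dim Y\ge d-2n$ by \cite[II.1.7]{Kol}.

Let $\mathbb{C}^*$ act on $V$ by $(\tau\cdot P)(u)=\tau^{md}P(u/\tau)$. Every orbit has a limit as $\tau\to0$. Therefore the fiber $Y_0$ over $0$ of the closure of $\{(\tau,\tau\cdot P)\mid P\in Y\}$ in $\mathbb{A}^1\times V$ is non-empty, and $\dim Y_0=\dim Y$.

Let $P\in Y_0$, and write $P=hQ$, where $h$ is the monic greatest common divisor of the $P_i$. Then $Q$ defines a morphism $g\colon\p^1\to X$ with $g(\infty)=z$, of some degree $d'\ge 0$, and $\deg h=m(d-d')$. The point $P$ is the limit of a one-parameter family of morphisms sending $0$ to $x$ and $\tau$ to $x'$, with $\tau\to 0$. Resolve the indeterminacies of this family. Its special fiber then consists of $g$ and, over each root $u$ of $h$, a tree of rational curves on which $mA$ has degree $\textup{ord}_u(h)$. Thus every root of $h$ has multiplicity at least $m$. The image of the tree over $0$ contains $x$ and $x'$, so that $\textup{ord}_0(h)\ge md_0$. It follows that $h$ has at most $d-d'-d_0$ distinct non-zero roots.

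Since $g$ is free or constant, the morphisms $g$ of degree $d'$ with $g(\infty)=z$ depend on $d'$ parameters. We obtain $d-2n\le\dim Y_0\le d-d_0$, as required.
\end{proof}

We now propagate multiplicities along these chains, following the method of Nadel \cite{Nad} and Campana \cite{Cam}.

\begin{lemma}\label{lemma:volume}
We have $A^n\le(2nm)^{2n^2}$.
\end{lemma}

\begin{proof}
Let $\Delta=\frac1q\textup{div}(\sigma)$ with $0\neq\sigma\in H^0(X,qA)$. Let $g\colon\p^1\to X$ be the normalization of a rational curve $C$ of degree $d$, and set $\mu=\mult_C\Delta$. Since $\Omega^1_X(2mA)$ is globally generated, the summands of $g^*\Omega_X^1$ have degree at least $-2md$. Their degrees add up to $-d$, so each of them is at most $2(n-1)md$. The derivatives of $\sigma$ of order $q\mu$ define a non-zero section of $g^*\big(\textup{Sym}^{q\mu}\Omega^1_X\otimes\sO_X(qA)\big)$, which vanishes to order at least $q(\mult_p\Delta-\mu)$ over a point $p\in C$. Hence $\mult_p\Delta-\mu\le2(n-1)md\mu+d$. For any $p,p'\in C$, this gives
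$$1+\mult_p\Delta\le 2nmd\,(1+\mu)\le(2nm)^d(1+\mult_{p'}\Delta).$$
Join a point $x$ to a point outside $\Supp(\Delta)$ by Lemma \ref{lemma:chain}. We get $\mult_x\Delta\le(2nm)^{2n}$. As this holds for all $\Delta$, the lemma follows from \cite[Proposition 1.1.31]{Laz}.
\end{proof}

\begin{prop}\label{prop:count}
We have $\Lambda=O(n^7\log n)$.
\end{prop}

\begin{proof}
Embed $X$ in $\p^{2n+1}$ by sections of $mA$. By Lemma \ref{lemma:volume}, its degree is at most $\delta=(2nm)^{3n^2}$, so it is cut out set-theoretically by forms of degree at most $\delta$. The morphisms $\p^1\to X$ of degree $d$ are therefore parametrized by an open subset of a closed subset of $\mathbb{A}^{(2n+2)(md+1)}$ defined by equations of degree at most $\delta$. By B\'ezout's inequality, this set has at most $\delta^{(2n+2)(md+1)}$ irreducible components. The numerical class is constant on each of them. Now sum over $d\le2n$.
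\end{proof}

\section{Log canonical centers on Fano manifolds}

In this section we prove Propositions \ref{prop:isolated} and \ref{prop:special}. We begin with the usual way of cutting down lc centers, which goes back to \cite{AS}.

\begin{lemma}\label{lemma:cut}
Let $D$ be an effective $\Q$-divisor, $Z$ a stratum of $(X,D)$, and $\Omega\subset Z$ a closed subset in a neighborhood of which $(X,D)$ is lc. Let $\Delta$ be an effective $\Q$-divisor which meets $\Omega$ and does not contain $Z$. Let $\lambda\ge0$ be the largest number such that $(X,D+\lambda\Delta)$ is lc near $\Omega$. Then $(X,D+\lambda\Delta)$ has a stratum $Z'\subsetneq Z$ which meets $\Omega$. Moreover, $\lambda$ is rational, and $\lambda\,\mult_x\Delta\le n$ for all $x\in\Omega$.
\end{lemma}

\begin{proof}
Computing $\lambda$ on a log resolution, we see that it is rational and that the new pair has an lc center $W\subset\Supp(\Delta)$ which meets $\Omega$. The subvariety $Z$ is still a stratum. By \ref{say:lc}(1), we may take for $Z'$ a component of $Z\cap W$ through a point of $\Omega$. The last inequality is obtained by blowing up $x$.
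\end{proof}

Applying the lemma repeatedly with $\Omega=\{z\}$, we obtain the following.

\begin{cor}\label{cor:cut}
Let $Z$ be a stratum of $(X,D)$, let $z\in Z$ be a point at which $(X,D)$ is lc, and let $\Delta_1,\ldots,\Delta_r$ be effective $\Q$-divisors through $z$. Then there are rational numbers $\lambda_i\ge0$ such that $(X,D+\sum\lambda_i\Delta_i)$ is lc at $z$ and has a stratum through $z$ contained in $Z\cap\bigcap_i\Supp(\Delta_i)$.
\end{cor}

\begin{proof}[Proof of Proposition \ref{prop:isolated}]
Suppose that $D\notin\sE_x$. Then $t=\max\{t'\ge 0\mid A+t'D\in\sE_x\}$ is a positive rational number. Choose an integer $p\ge2$ such that $pD$ is integral and $q=p/t-1$ is a positive integer. Let $G\equiv\frac{p-1}{t}(A+tD)$ be an effective $\Q$-divisor which avoids $x$. The Cartier divisor $M=qA+pD$ satisfies
$$M-(K_X+D+G)\equiv\tfrac1tA.$$
By Nadel vanishing (\cite[Theorem 9.4.8]{Laz}), every section of $M$ on the subscheme defined by the multiplier ideal of $D+G$ extends to $X$. Since $x$ is an isolated point of this subscheme, $M$ has a section which does not vanish at $x$. Thus $A+\frac pqD\in\sE_x$. This is absurd, since $p/q>t$.
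\end{proof}

\begin{cor}\label{cor:isolated}
Let $D$ be an effective $\Q$-divisor, and let $x\in X$.
\begin{enumerate}
\item If $\{x\}$ is an lc center of $(X,D)$, then $D\in\sE_x$.
\item If $\mult_xD<1$, then $D+nmA\in\sE_x$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $H_0,\ldots,H_n$ be general members of $|mA|$ through $x$. In case (1), Bertini's theorem shows that $x$ is an isolated non-klt point of $(1-\varepsilon)D+\eta H_0$ for $0<\varepsilon\ll\eta\ll1$. We apply Proposition \ref{prop:isolated} and pass to the limit. In case (2), the pair $(X,D)$ is klt at $x$ by \cite[Proposition 9.5.13]{Laz}, and $x$ is an isolated non-klt point of $D+\frac{n}{n+1}\sum H_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:special}]
Consider the lc pairs $(X,D)$ with $D\equiv\lambda A$ and $\lambda<1$ whose smallest stratum $Z$ satisfies $\lambda\le\codim(Z)/(n+1)$. The pair $(X,0)$ is one of them. Choose one for which $\dim Z$ is minimal, and let $y$ be any point of $Z$.

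Let $\Delta\equiv A$ be effective with $y\notin\Supp(\Delta)$, and let $\lambda'$ be its log canonical threshold with respect to $(X,D)$. Suppose that $\lambda'<1/(n+1)$. Then $\lambda+\lambda'<1$. The pair $(X,D+\lambda'\Delta)$ has $Z$ as a stratum, and it has another stratum inside $\Supp(\Delta)$. By \ref{say:lc}(2), its smallest stratum is strictly contained in $Z$, contrary to our choice. Hence $\lambda'\ge1/(n+1)$, and a fortiori $\big(X,\frac1{n+1}\Delta\big)$ is lc.
\end{proof}

For the rest of the paper, we fix a point $y$ as in Proposition \ref{prop:special}.

\begin{cor}\label{cor:special}
Let $v$ be a rational class such that $A+v$ and $A-v$ lie in $\sE_y$. Then $5n^2A\pm v$ are nef.
\end{cor}

\begin{proof}
Choose effective $\Q$-divisors $\Delta_\pm\equiv A\pm v$ which avoid $y$. Proposition \ref{prop:special}, applied to their average, shows that $\big(X,\frac{1}{2n+2}\Delta_\pm\big)$ is lc. By \ref{say:lc}(3), the classes $(4n^2+2n-1)A\pm v$ are nef.
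\end{proof}

\section{Mori chambers and rational curves}

In this section we relate the facets of the cones $\sE_Z$ to rational curves of degree at most $2n$.

\begin{say}[Mobile degrees]\label{say:mobile}
Let $Z\subset X$ be a subvariety of dimension $d\ge1$, and let $L\in\sE_Z$ be a rational class. Take $q$ such that the section ring of $qL$ is generated in degree one, and take a resolution of $Z$ on which the linear system induced by $|qL|$ has a base point free mobile part. We denote by $P(L)$ this mobile part divided by $q$. It is a nef $\Q$-divisor, and we identify it with its pullbacks to higher resolutions. The map $P$ is homogeneous, $P(A)$ is the pullback of $A$, and $P(L+L')-P(L)-P(L')$ is $\Q$-linearly equivalent to an effective divisor.

There are countably many rational classes. Thus a very general point $z\in Z$ has the following properties: $\sE_z=\sE_Z$, the chosen resolutions are isomorphisms over $z$, and the strict transform of any curve $C\subset Z$ through $z$ has non-negative intersection with every big divisor of the form $P(L')-P(L)$. For such a curve, we write $L\circ C$ for the intersection of $P(L)$ with its strict transform. In other words, $q\,(L\circ C)$ is the degree of the mobile part of the system induced by $|qL|$ on the normalization of $C$. If $L\in\sE_x$ for all $x\in C$, then $L\circ C=L\cdot C$.

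We say that $(C,\ell)$ is a \emph{$Z$-pair at $z$} if $C\subset Z$ is a rational curve through $z$, and $\ell\in\N_1(X)$ satisfies
$$A\cdot\ell\le2n\qquad\text{and}\qquad L\circ C\le L\cdot\ell\quad\text{for all rational }L\in\sE_Z.$$
In this case $\ell\in\sE_Z^\vee$ and $A\cdot C\le 2n$.
\end{say}

\begin{prop}\label{prop:facet}
Let $D$ be an effective $\Q$-divisor, $Z$ a stratum of $(X,D)$, and $\mathfrak r$ an extremal ray of $\sE_Z^\vee$. Suppose that $D\cdot\mathfrak r<0$, or that $Z=X$ and $D=0$. Then $\dim Z\ge1$, and at a very general point $z\in Z$ there is a $Z$-pair $(C,\ell)$ such that $\ell$ spans $\mathfrak r$ and $(A-D)\cdot\ell\le2n$.
\end{prop}

\begin{proof}
\textit{Step 1. Choice of a model.} By \cite[Proposition 1.11]{HK}, $\Psef(X)$ is a finite union of Mori chambers
$$g^*\Nef(X')\oplus\textstyle\sum_E\mathbb{R}_{\ge0}E,$$
where $g\colon X\dashrightarrow X'$ is a birational contraction onto a $\Q$-factorial projective variety whose nef divisors are semiample, and $E$ runs through the $g$-exceptional prime divisors. The stable base locus is constant in the interior of a chamber, so $\sE_Z$ is a union of chambers. Pick one of them which has a facet in $\mathfrak r^\perp$.

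A rational class $L$ in the interior of this chamber satisfies $L-\varepsilon A\in\sE_z$ for small $\varepsilon>0$. Since $g$ is defined by a multiple of $L$, it is an isomorphism near $z$. Let $Z'$ and $D'$ be the strict transforms of $Z$ and $D$ on $X'$.

The ray $\mathfrak r$ does not vanish on $g^*\N^1(X')$. Otherwise, as $g^*g_*A-A$ is effective and exceptional, we would have $A\cdot\mathfrak r\le0$. Hence our facet is spanned by the divisors $E$ and the pullback of a facet of $\Nef(X')$. Let $\psi\colon X'\to Y$ be the corresponding elementary contraction. For every curve $C'$ contracted by $\psi$, the linear form $L\mapsto g_*L\cdot C'$ spans $\mathfrak r$. In particular, $-(K_{X'}+D')=g_*(A-D)$ is $\psi$-ample.

\medskip

\textit{Step 2. The fibers of $\psi_{|Z'}$ have positive dimension.} If $Z=X$, this holds because the classes in $\mathfrak r^\perp$ are not big. Suppose that $D\cdot\mathfrak r<0$ and that $\psi_{|Z'}$ is generically finite onto its image. Pull back to $X$ hyperplane sections of $Y$ cutting out $\psi(g(z))$. We get effective divisors $\Delta_i$ through $z$, with $\Delta_i\cdot\mathfrak r=0$, such that $z$ is isolated in $Z\cap\bigcap\Supp(\Delta_i)$. By Corollary \ref{cor:cut}, $\{z\}$ is an lc center of some pair $(X,D+\sum\lambda_i\Delta_i)$. By Corollary \ref{cor:isolated}(1), we have $D+\sum\lambda_i\Delta_i\in\sE_z=\sE_Z$. This contradicts $D\cdot\mathfrak r<0$.

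\medskip

\textit{Step 3. The curve.} Let $\nu\colon W\to Z'$ be the normalization. Adjunction for lc centers (\cite[Theorem 1.2]{FH}), which requires log canonicity only at the generic point of $Z'$, gives
$$\nu^*(K_{X'}+D')=K_W+B_W+M_W,$$
where $B_W$ is effective and $M_W$ is the pushforward of a nef divisor on a resolution. If $Z=X$, this holds with $B_W=M_W=0$.

Let $F$ be a component of a general fiber of $W\to Y$, and let $\Gamma\subset F$ be a general complete intersection curve. Then $\Gamma$ lies in the smooth loci of $F$ and $W$, and $(B_W+M_W)\cdot\Gamma\ge0$. Thus $-K_F\cdot\Gamma\ge H\cdot\Gamma>0$, where $H$ is the ample divisor $-\nu^*(K_{X'}+D')_{|F}$. By the theorem of Miyaoka and Mori (\cite[II.5.8]{Kol}), every point of $\Gamma$ lies on a rational curve $C'\subset F$ with
$$H\cdot C'\le2\dim F\,\frac{H\cdot\Gamma}{-K_F\cdot\Gamma}\le2n.$$
Take such a curve through the point over $g(z)$, identify it with its image in $X'$, and let $C$ be its strict transform on $X$. Define $\ell$ by $L\cdot\ell=g_*L\cdot C'$. Then $\ell$ spans $\mathfrak r$, and $A\cdot\ell\le(A-D)\cdot\ell\le2n$. Sections of $qL$ push forward to sections of $q\,g_*L$, so $L\circ C\le g_*L\cdot C'$ for every rational $L\in\sE_Z$.
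\end{proof}

\begin{cor}\label{cor:flag}
Let $\gamma\in\sE_y^\vee$ be non-zero. There exist a subvariety $Z\ni y$, finitely many $Z$-pairs $(C_j,\ell_j)$ at a very general point of $Z$, and numbers $\mu_j>0$ such that
$$\gamma-\sum\mu_j\ell_j\in\sE_y^\vee\qquad\text{and}\qquad\sum\mu_j\ge\frac{A\cdot\gamma}{2n^2}.$$
\end{cor}

\begin{proof}
Choose a subvariety $Z\ni y$ which is maximal with the property $\gamma\in\sE_Z^\vee$. We claim that Proposition \ref{prop:facet} applies to some extremal ray $\mathfrak r$ of the smallest face of $\sE_Z^\vee$ containing $\gamma$. This is clear if $Z=X$.

Suppose that $Z\ne X$. A subvariety $Z_1$ satisfies $\gamma\in\sE_{Z_1}^\vee$ if and only if it lies in every effective divisor which is negative on $\gamma$. Hence $Z$ is a component of the intersection of finitely many such divisors $\Delta_i$. Apply Corollary \ref{cor:cut} to the stratum $X$ of $(X,0)$ and a general point $z\in Z$. We obtain a non-zero divisor $D=\sum\lambda_i\Delta_i$ with an lc center through $z$ contained in $Z$. All lc centers of divisors of this form belong to a finite list, read off from a log resolution of $\sum\Delta_i$. As $z$ is general, the center is $Z$ itself. Since $D\cdot\gamma<0$, the claim follows.

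Subtract from $\gamma$ the largest element of $\mathfrak r$ which leaves the difference in $\sE_Z^\vee$. The difference lies in a smaller face. Enlarge $Z$ if possible, and repeat. This process ends, and it writes $\gamma$ as a sum of elements of rays attached to a chain of at most $n$ positive dimensional subvarieties through $y$. One of these subvarieties accounts for a degree of at least $(A\cdot\gamma)/n$. We conclude by Proposition \ref{prop:facet}, since $A\cdot\ell\le2n$ for a $Z$-pair.
\end{proof}

The next result produces singular points of definite multiplicity.

\begin{prop}\label{prop:multiplicity}
Let $(C_j,\ell_j)$ be finitely many $Z$-pairs at a very general point of a subvariety $Z$. Let $b>0$, and let $\gamma=\sum\mu_j\ell_j$ with $\mu_j>0$ and $\sum\mu_j\ge24nb$. Let $\sP\subset\sE_Z$ be a compact convex set such that $L\cdot\gamma\le b$ for all $L\in\sP$. Then one of the curves $C_j$, say $C$, has the following property: every effective $\Q$-divisor $\Delta$ with class in $\sP$ and $\Delta\cdot C\ge\frac12$ has multiplicity at least $\theta$ at some point of $C$.
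\end{prop}

\begin{proof}
Set $d=\dim Z$ and $\delta=nm\theta=1/(48n^2)$. Let $\sP'$ be the set of rational points of $\sP+\delta A$, which we may assume to be non-empty. The function $L\mapsto P(L)^d$ is positive and bounded on $\sP'$. Choose $L_0\in\sP'$ at which it is at least half of its supremum, and set $P_0=P(L_0)$. For $L\in\sP'$, we have
$$2P_0^d\ \ge\ P\Big(\frac{dL_0+L}{d+1}\Big)^d\ \ge\ \Big(\frac{dP_0+P(L)}{d+1}\Big)^d\ \ge\ \Big(\frac{d}{d+1}\Big)^dP_0^{d-1}\cdot P(L).$$
Thus $P_0^{d-1}\cdot P(L)<6P_0^d$, and $6dP_0-P(L)$ is big by Siu's inequality (\cite[Theorem 2.2.15]{Laz}).

Choose the pair $(C,\ell)$ among the $(C_j,\ell_j)$ for which $L_0\cdot\ell$ is smallest. Then
$$L_0\cdot\ell\le\frac{b}{\sum\mu_j}+2n\delta\le\frac1{12n}.$$
By \ref{say:mobile}, we conclude that $L\circ C\le6d\,(L_0\circ C)\le\frac12$ for all $L\in\sP'$.

Let $\Delta$ be as in the statement, and suppose that $\mult_x\Delta<\theta$ for all $x\in C$. Corollary \ref{cor:isolated}(2), applied to $\theta^{-1}\Delta$, shows that $\Delta+\delta A\in\sE_x$ for all $x\in C$. Hence $(\Delta+\delta A)\circ C=(\Delta+\delta A)\cdot C>\frac12$, a contradiction.
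\end{proof}

\section{Sparse systems of divisor classes}

In this section we exploit the bound on $\#\sC$. The argument combines the Dvoretzky--Rogers lemma with random selection, in the spirit of the constructions of cubes in normed spaces by Figiel and Johnson \cite{FJ} and by Alon and Milman \cite{AM}. We set
$$w=100n^2,\qquad R=17n^2w^2\Lambda,\qquad s=(8nw\Lambda)^2,\qquad r=\lfloor\rho(X)/2\rfloor.$$

\begin{prop}\label{prop:sparse}
Suppose that $\sqrt r\ge256nw$. Then there are rational classes $v_1,\ldots,v_k\in\N^1(X)$, with $k\ge\sqrt r/(32nw)$, such that the following holds.
\begin{enumerate}
\item For every $\gamma\in\NE(X)$, we have $\sum_i|v_i\cdot\gamma|\le R\,A\cdot\gamma$.
\item For every $C\in\sC$, there is a set $S_C$ of at most $s$ indices such that $\sum_{i\notin S_C}|v_i\cdot C|\le\frac12$.
\item If $t\in[0,1]^k$ and $A-\sum t_iv_i\in\sE_y$, then $\sum t_i\le k/2$.
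\end{enumerate}
\end{prop}

\begin{proof}
Define a norm on $\N^1(X)$ by $\|u\|=\min\{a\ge0\mid aA\pm u\text{ are nef}\}$. By the Dvoretzky--Rogers lemma (\cite[Theorem 3.4]{MS}), there are a Euclidean norm $|\cdot|\ge\|\cdot\|$ and orthonormal vectors $u_1,\ldots,u_r$ with $\|u_i\|\ge\frac14$. After shrinking and perturbing them slightly, we obtain rational classes $u_i$ with
$$\|u_i\|>\tfrac15\qquad\text{and}\qquad\textstyle\sum_i(u_i\cdot\gamma)^2\le(A\cdot\gamma)^2\quad\text{for all }\gamma\in\NE(X).$$
By Corollary \ref{cor:special}, one of the classes $A\pm25n^2u_i$ lies outside $\sE_y$. Changing signs if needed and setting $v_i=wu_i$, we find $\gamma_i\in\sE_y^\vee$ with $A\cdot\gamma_i=1$ and $v_i\cdot\gamma_i\ge4$. By the Cauchy--Schwarz inequality, $\sum_{i\le r}|v_i\cdot\gamma|\le w\sqrt r\,A\cdot\gamma$ for all $\gamma\in\NE(X)$.

Let $I$ be a random subset of $\{1,\ldots,r\}$, each index being chosen independently with probability $p=1/(16nw\sqrt r)$. Notice that $pr\ge16$. By Chebyshev's inequality,
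\begin{equation}\label{eq:size}
\#I\ge pr/2
\end{equation}
with probability at least $\frac34$. The sum below has expectation at most $p^2rw\sqrt r\le pr/16$, so that
\begin{equation}\label{eq:cross}
\sum_{i,j\in I,\ i\ne j}|v_i\cdot\gamma_j|\le pr/2
\end{equation}
with probability at least $\frac78$.

Fix $C\in\sC$ and set $x_i=|v_i\cdot C|$. Then $\sum x_i^2\le(2nw)^2$ and $p\sum x_i\le\frac18$. Let $\Sigma_C$ be the sum of the $x_i$ over those $i\in I$ for which $x_i\le1/(4\Lambda)$. Since $\exp(u)\le1+2u$ on $[0,1]$, the expectation of $\exp(4\Lambda\Sigma_C)$ is at most $\exp(8\Lambda p\sum x_i)\le\exp(\Lambda)$. Hence $\Sigma_C>\frac12$ with probability at most $\exp(-\Lambda)\le1/(8\,\#\sC)$.

We can therefore choose $I$ satisfying \eqref{eq:size}, \eqref{eq:cross}, and $\Sigma_C\le\frac12$ for all $C\in\sC$. Renumber so that $I=\{1,\ldots,k\}$, and set $S_C=\{i\in I\mid x_i>1/(4\Lambda)\}$. The bound on $\sum x_i^2$ gives $\#S_C\le s$ and $\sum_{i\in S_C}x_i\le16n^2w^2\Lambda$. This proves (2). It also proves (1), because $\sC$ spans $\NE(X)$.

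Finally, let $t$ be as in (3). Intersecting $A-\sum t_iv_i$ with $\gamma_1+\cdots+\gamma_k$, and using \eqref{eq:size} and \eqref{eq:cross}, we get $0\le k-4\sum t_i+k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Theorem \ref{thm:main} follows at once from Proposition \ref{prop:count} and the result below.

\begin{thm}\label{thm:lambda}
We have $\rho(X)=O(n^{118}\Lambda^{12})$.
\end{thm}

\begin{say}[A linear program]\label{say:lp}
We may assume that $\sqrt r\ge256nw$. Fix $v_1,\ldots,v_k$ as in Proposition \ref{prop:sparse}. For $t\in[0,1]^k$, write
$$L(t)=A-\sum t_iv_i\qquad\text{and}\qquad|t|=\sum t_i.$$
For $S\subset\{1,\ldots,k\}$, let $Q_S$ be the set of those $t\in[0,1]^k$ with $t_i=0$ for all $i\in S$. By Proposition \ref{prop:sparse}(2),
\begin{equation}\label{eq:half}
L(t)\cdot C\ge\tfrac12\qquad\text{for }C\in\sC\text{ and }t\in Q_{S_C}.
\end{equation}
Given a non-empty finite set $T\subset X$, set
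$$\phi(T,S)=\#S+\max\big\{|t|\ \big|\ t\in Q_S,\ L(t)\in\sE_T\big\}\qquad\text{and}\qquad\phi(T)=\min_S\phi(T,S).$$
The maximum is taken over a rational polytope containing $0$, so it is attained at a rational point. By linear programming duality, there is a class $\gamma\in\sE_T^\vee$ such that
\begin{equation}\label{eq:dual}
L(t)\cdot\gamma\le\phi(T,S)-\#S-|t|\qquad\text{for all }t\in Q_S.
\end{equation}
\end{say}

\begin{prop}\label{prop:one_point}
Set $B=(n+1)(R+1)\,n^2s\,(48+\theta^{-1})$. For every finite set $T\ni y$ and every point $x\in X$, we have
$$\phi(T\cup\{x\})\ge\phi(T)-B.$$
\end{prop}

\begin{proof}
Choose $x$ and $S$ so that $\phi(T\cup\{x\},S)$ is as small as possible, and write this value as $\#S+e$. Suppose, for a contradiction, that $\phi(T)>\#S+e+B$. Set
$$\Omega=\{x'\in X\mid\phi(T\cup\{x'\},S)=\#S+e\}.$$
Call an effective $\Q$-divisor \emph{admissible of value $|t|$} if its class is $L(t)$, where $t\in Q_S$ is a given rational vector with $L(t)\in\sE_T$. Then $\Omega$ is the intersection of the supports of the admissible divisors of value greater than $e$. In particular it is closed, and it contains $x$.

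We construct successively divisors $D=\sum\lambda_i\Delta_i$, with $\lambda_i\ge0$ and $\Delta_i$ admissible of value $e_i$, together with strata $Z$ of $(X,D)$, such that $Z$ meets $\Omega$ and $(X,D)$ is lc near $Z\cap\Omega$. We start from $D=0$ and $Z=X$. A step consists in choosing an admissible divisor $\Delta$ which meets $Z\cap\Omega$ and does not contain $Z$, and in applying Lemma \ref{lemma:cut} to the closed set $Z\cap\Omega$. Each step lowers $\dim Z$. We will show that $n+1$ steps can be performed, which is absurd. We keep track of the quantity
$$\varepsilon(D)=\sum\lambda_i(e_i-e).$$

\textit{The first step.} Since $\phi(T,S)\ge\phi(T)$, there is an admissible divisor $\Delta_1$ of value $e_1>e+B$ which avoids $y$. The class $(R+1)A-\Delta_1$ is nef by Proposition \ref{prop:sparse}(1), so it is also represented by an effective $\Q$-divisor which avoids $y$. Proposition \ref{prop:special} now shows that $\lambda_1\ge1/\big((n+1)(R+1)\big)$. Thus the first step contributes at least $n^2s(48+\theta^{-1})$ to $\varepsilon(D)$.

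We will see that each later step decreases $\varepsilon(D)$ by at most $ns\theta^{-1}$. So suppose that between $1$ and $n$ steps have been performed, and that consequently
\begin{equation}\label{eq:excess}
\varepsilon(D)\ge48n^2s.
\end{equation}

\textit{Case 1. Suppose that $Z\not\subset\Omega$.} Take for $\Delta$ an admissible divisor of value greater than $e$ which does not contain $Z$. It contains $\Omega$, and this step does not decrease $\varepsilon(D)$.

\medskip

\textit{Case 2. Suppose that $Z\subset\Omega$.} Let $z\in Z$ be very general. Apply \eqref{eq:dual} to $T\cup\{z\}$ and $S$. We get a class $\gamma\in(\sE_T\cap\sE_Z)^\vee=\sE_T^\vee+\sE_Z^\vee$ such that
\begin{equation}\label{eq:dual_Z}
L(t)\cdot\gamma\le e-|t|\qquad\text{for all }t\in Q_S.
\end{equation}
In particular, $D\cdot\gamma\le-\varepsilon(D)$. Write $\gamma$ as the sum of an element of $\sE_T^\vee$ and of elements of extremal rays of $\sE_Z^\vee$. Let $\gamma'$ be the sum of those terms of the second kind on which $D$ is negative. Since $D\in\sE_T$, we have $D\cdot\gamma'\le-\varepsilon(D)<0$. By Proposition \ref{prop:facet}, $\dim Z\ge1$ and $\gamma'=\sum\mu_j\ell_j$, where the $(C_j,\ell_j)$ are $Z$-pairs at $z$ with $-D\cdot\ell_j\le2n$. From \eqref{eq:excess} we obtain
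$$\sum\mu_j\ge\frac{\varepsilon(D)}{2n}\ge24ns.$$

Let $\sP$ be the set of classes $L(t)\in\sE_T\cap\sE_Z$ with $t\in Q_S$ and $|t|\ge e-s$. For $L\in\sP$, we have $L\cdot\gamma'\le L\cdot\gamma\le s$ by \eqref{eq:dual_Z}. Let $C\subset Z$ be the curve given by Proposition \ref{prop:multiplicity} for $\gamma'$, $\sP$ and $b=s$.

By the choice of $x$ and $S$, we have $\phi(T\cup\{z\},S\cup S_C)\ge\#S+e$. Hence there is a rational $t\in Q_{S\cup S_C}$ with $|t|\ge e-s$ and $L(t)\in\sE_T\cap\sE_Z$. Let $\Delta\equiv L(t)$ be an effective $\Q$-divisor which avoids $z$. By \eqref{eq:half} and Proposition \ref{prop:multiplicity}, it has multiplicity at least $\theta$ at some point of $C$, hence at some point of $Z=Z\cap\Omega$. We may therefore use $\Delta$ for the next step, and its coefficient is at most $n\theta^{-1}$ by Lemma \ref{lemma:cut}. This decreases $\varepsilon(D)$ by at most $ns\theta^{-1}$, as announced.
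\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lambda}]
Set
$$u=2n(R+1),\qquad N=2u\theta^{-1},\qquad b=BN^2+s.$$
Notice that $N$ is an integer. We claim that
\begin{equation}\label{eq:bound_k}
k<96n^3Rb.
\end{equation}
Suppose that this fails.

\medskip

\textit{Step 1. A curve.} Choose $S$ with $\phi(\{y\},S)=\phi(\{y\})$, and let $\gamma\in\sE_y^\vee$ be as in \eqref{eq:dual}. By Proposition \ref{prop:sparse}(3), we have $\phi(\{y\})\le\phi(\{y\},\emptyset)\le k/2$. Let $t$ be the indicator vector of the complement of $S$. Then Proposition \ref{prop:sparse}(1) and \eqref{eq:dual} give
$$-R\,A\cdot\gamma\le L(t)\cdot\gamma\le\phi(\{y\})-k\le-k/2.$$
By Corollary \ref{cor:flag}, there are a subvariety $Z\ni y$, $Z$-pairs $(C_j,\ell_j)$ at a very general point $z\in Z$, and a class $\gamma'=\sum\mu_j\ell_j$ with
$$\gamma-\gamma'\in\sE_y^\vee\qquad\text{and}\qquad\sum\mu_j\ge\frac{k}{4n^2R}\ge24nb.$$
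Let $\sP$ be the set of classes $L(t)\in\sE_y$ with $t\in Q_S$ and $L(t)\cdot\gamma\le b$. Then $\sP\subset\sE_Z$, and $L\cdot\gamma'\le b$ for $L\in\sP$. Let $C$ be the curve given by Proposition \ref{prop:multiplicity}.

\medskip

\textit{Step 2. An average.} We define finite sets $T_1\subset T_2\subset\cdots$ with $\#T_j\le1+(j-1)N$, and effective $\Q$-divisors $\Delta_1,\ldots,\Delta_N$. Start with $T_1=\{y\}$. Given $T_j$ with $j\le N$, repeated use of Proposition \ref{prop:one_point} yields
$$\phi(T_j,S\cup S_C)\ge\phi(T_j)\ge\phi(\{y\})-BN^2.$$
Thus there is a rational $t\in Q_{S\cup S_C}$ with $L(t)\in\sE_{T_j}$ and $|t|\ge\phi(\{y\})-\#S-b$. By \eqref{eq:dual}, we have $L(t)\in\sP$. Since $\sE_y\subset\sE_z$, we can choose an effective $\Delta_j\equiv L(t)$ which avoids $T_j\cup\{z\}$. In particular, $\Delta_j$ does not contain $C$, and
$$\Delta_j\cdot C\ge\tfrac12\qquad\text{and}\qquad\sum_{x\in C}\mult_x\Delta_j\le\Delta_j\cdot C\le u$$
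by \eqref{eq:half} and Proposition \ref{prop:sparse}(1). So at most $N$ points $x\in C$ satisfy $\mult_x\Delta_j\ge\theta/2$. We add them to $T_j$ to form $T_{j+1}$.

Set $\Delta=\frac1N\sum\Delta_j$. Its class lies in $\sP$, and $\Delta\cdot C\ge\frac12$. For a given $x\in C$, at most one of the $\Delta_j$ has multiplicity at least $\theta/2$ at $x$, because all the later ones then avoid $x$. Hence
$$\mult_x\Delta<\frac\theta2+\frac uN=\theta\qquad\text{for all }x\in C.$$
This contradicts the choice of $C$, and proves \eqref{eq:bound_k}.

\medskip

\textit{Step 3. The constants.} We have $\theta^{-1}=O(n^6)$, $R=O(n^6\Lambda)$ and $s=O(n^6\Lambda^2)$. Hence $B=O(n^{21}\Lambda^3)$, $N=O(n^{13}\Lambda)$ and $b=O(n^{47}\Lambda^5)$. By \eqref{eq:bound_k}, $k=O(n^{56}\Lambda^6)$. Since $\sqrt r\le32nwk$ and $\rho(X)\le2r+1$, the theorem follows.
\end{proof}

We end with an example showing that the ampleness of $-K_X$ is needed in Theorem \ref{thm:main}.

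\begin{exmp}\label{exmp:weak}
Let $Y$ be the smooth projective toric variety whose fan consists of the Weyl chambers of the root system $A_n$. It has dimension $n$, and $-K_Y$ is nef and big (see \cite{BB}). The rays of the fan correspond to the non-empty proper subsets of $\{0,\ldots,n\}$, so that $\rho(Y)=2^{n+1}-n-2$.
\end{exmp}

\end{document}
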